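\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bs}{\beta^\star}
\newcommand{\bh}{\widehat\beta}
\newcommand{\bt}{\widetilde\beta}
\newcommand{\fl}{\underline{f}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\One}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Inference on robust regression with many covariates:\\ Huber's conjecture for symmetric errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
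Regression M-estimators with a bounded score are a standard tool for heavy-tailed data. For least squares, every linear contrast is asymptotically normal once the largest leverage $h$ tends to zero, whatever the number $p$ of covariates. Huber conjectured that this remains true for M-estimators when the loss and the errors are symmetric. We show that the conjecture is false, and that it fails by exactly one logarithm. For an arbitrary fixed design, all contrasts are asymptotically normal with the classical variance if $h\to0$ and $h\log p$ stays below a constant. If $h\log p$ exceeds a larger constant, normality can fail, even for Huber's loss with Gaussian errors and a unique minimizer. For balanced designs the critical dimension is therefore of order $n/\log n$, whereas earlier results for such scores required $p\ll n^{2/3}$. The proof applies the decorrelated score to the change in the estimator caused by a single observation. We also give valid standard errors, an application to smoothed median regression, and a class of bounded scores for which the conjecture holds as stated.
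\end{abstract}

\section{Introduction}

Least squares has an unusually simple large-sample theory. Consider the linear model
\begin{equation}\label{eq:model}
y_i=x_i^\top\bs+\ve_i,\qquad i=1,\dots,n,
\end{equation}
with a deterministic design $X\in\R^{n\times p}$, and define the leverages
\[
h_i=x_i^\top(X^\top X)^{-1}x_i,\qquad h=\max_i h_i .
\]
If the errors are i.i.d.\ and centered with finite variance, then $h\to0$ makes every linear contrast of the least squares estimator asymptotically normal, and for non-Gaussian errors this condition is also necessary \citep{Huber1973}. The dimension plays no further role. Since $\sum_ih_i=p$, a balanced design has $h\asymp p/n$, and the condition reads $p=o(n)$.

When the errors have heavy tails or contain outliers, one replaces the square by a convex loss $\rho$ with a bounded derivative $\psi=\rho'$, called the score:
\begin{equation}\label{eq:M}
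\bh\in\argmin_{b\in\R^p}\sum_{i=1}^n\rho(y_i-x_i^\top b).
\end{equation}
The usual confidence interval for $a^\top\bs$ rests on the approximation
\begin{equation}\label{eq:classical}
\frac{a^\top(\bh-\bs)}{\norm{a}_X}\to_d \mathcal N\Big(0,\frac{\E\psi(\ve)^2}{\{\E\psi'(\ve)\}^2}\Big),
\qquad \norm{a}_X^2=a^\top(X^\top X)^{-1}a .
\end{equation}
How many covariates does this approximation tolerate? In general $\bh$ has a bias that grows with $p$. The bias disappears when both $\rho$ and the error distribution are symmetric. For that case \citet[Section 7.4]{Huber1981} conjectured that $h\to0$ may already be sufficient, as it is for least squares. His setting is a convex loss with a bounded, sufficiently smooth score, an arbitrary design, and an arbitrary contrast. This paper answers his question.

\paragraph{Prior work}
\citet{Huber1973} proved \eqref{eq:classical} under $hp^2\to0$, and \citet{YohaiMaronna1979} under $hp^{3/2}\to0$. \citet{Portnoy1985} obtained it under $(p\log n)^{3/2}/n\to0$ for designs that resemble random samples. \citet{Mammen1989} derived a stochastic expansion for general designs under $hn^{1/3}(\log n)^{2/3}\to0$. As far as we know, these are the best published conditions for bounded scores and fixed designs, also in the symmetric case. Both of the last two require $p\ll n^{2/3}$. The same exponent appears in the analysis of the jackknife for smooth Z-estimators by \citet{Lin2024}.

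A second line of work lets $p/n$ tend to a positive constant, where \eqref{eq:classical} no longer holds. \citet{ElKaroui2013}, \citet{DonohoMontanari2016} and \citet{Bellec2022} treat Gaussian designs. The work closest to ours is \citet{Lei2018}, who prove normality of individual coordinates for fixed designs with a second-order Poincar\'e inequality. They require $\psi'$ to be bounded away from zero, which excludes every bounded score, and they impose conditions on the design beyond its leverages.

Non-differentiable scores were studied by \citet{Welsh1989} and \citet{HeShao2000}, and recently for panel designs by \citet{ChiangWu2026} and \citet{Arellano2026}. For the smoothed quantile regression of \citet{Fernandes2021}, \citet{He2023} prove normality under $p^{8/3}/n\to0$, without assuming symmetry.

The leading term of our expansion is the decorrelated score \citep{Neyman1959,NingLiu2017}, in the form that \citet{DaiKolar2020} use for varying-coefficient quantile regression. There the score is projected on a row of the inverse Hessian of the \emph{expected} loss, which makes it insensitive to the estimation error even when the sample loss is not twice differentiable.

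\paragraph{Our contribution} The results are the following.
\begin{itemize}
\item We prove \eqref{eq:classical} for every design and every contrast when $h\to0$ and $h\log p$ is below a constant. For smooth scores the errors may have any symmetric law with $\E\psi'(\ve)>0$ and $\E\psi(\ve)^2>0$. Huber's score is covered under a condition on the error density. The errors need not be identically distributed, and the sandwich standard error is consistent.
\item We show that the logarithm is necessary, which disproves the conjecture. There are designs with $h\to0$ and $h\log p$ bounded for which a contrast of Huber's estimator, under Gaussian errors, has a two-point limit law.
\item We show that the conjecture does hold for Gaussian errors and scores that level off slowly, such as the arctangent.
\item For median regression with symmetric errors, we show that least absolute deviations can fail as soon as $hp\to\infty$, while a smoothed version has the classical limit whenever $h\log(2p)\to0$.
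\end{itemize}

\section{Preliminaries}

This section explains the method informally; the proofs are in Appendix~\ref{app}. Section~\ref{sec:ds} recalls the decorrelated score, and Section~\ref{sec:usual} shows why its usual analysis depends on $p$. Sections~\ref{sec:inc} and~\ref{sec:curv} describe the two steps that remove this dependence.

\subsection{The decorrelated score}\label{sec:ds}

Let $\gamma_i=\E\psi'(\ve_i)$. The Hessian of the expected loss at $\bs$ is $H=\sum_i\gamma_ix_ix_i^\top$. For a contrast $a\neq0$ put
\[
v=H^{-1}a,\qquad u=Xv\in\R^n,\qquad S_d(b)=\sum_iu_i\,\psi(y_i-x_i^\top b).
\]
The gradient of $\E S_d(b)$ at $\bs$ is $-a$. To first order, the decorrelated score $S_d$ thus depends on $b$ only through $a^\top b$. This suggests the expansion
\begin{equation}\label{eq:R}
a^\top(\bh-\bs)=\sum_iu_i\psi(\ve_i)+R_a ,
\end{equation}
which we take as the definition of $R_a$. The leading term has variance $\sigma_a^2=\sum_iu_i^2\,\E\psi(\ve_i)^2$. For i.i.d.\ errors, $\sigma_a^2/\norm{a}_X^2$ is the variance in \eqref{eq:classical}. The whole problem is to show that $R_a=o_p(\sigma_a)$.

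\subsection{Inference with many covariates}\label{sec:usual}

Normalize so that $X^\top X=I_p$ and $\norm a=1$. Because $S_d(\bh)=0$, we have $R_a=v^\top(H-\bar K)(\bh-\bs)$, where $\bar K$ is the sample Hessian averaged between $\bs$ and $\bh$. Decorrelation makes $\norm{(H-\bar K)v}$ small, of order $\sqrt h$. But $\norm{\bh-\bs}$ is of order $\sqrt p$. A bound by the product of the two norms therefore cannot give better than $\sqrt{hp}$.

\subsection{Decorrelating one observation at a time}\label{sec:inc}

Under symmetry $R_a$ is an odd function of the errors. It has mean zero, so only its variance matters. The variance is controlled by the changes in $R_a$ when one error $\ve_j$ changes sign. Such a change moves the estimator by a vector $d^j$ that is close to a multiple of $K^{-1}x_j$, where $K$ is the sample Hessian. We apply decorrelation to these vectors. The main part of the change in $R_a$ is a bounded multiple of $v^\top(H-K)K^{-1}x_j$, and
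\[
\sum_j\{v^\top(H-K)K^{-1}x_j\}^2=\norm{K^{-1}(H-K)v}^2 .
\]
The right side is of order $h$, and the factor $\sqrt p$ is gone.

The difficulty is that each sign change has its own path and its own averaged Hessian. The resulting $n$ Taylor errors have to be summed without losing a power of $p$. Lemma~\ref{lem:flip} does this by bounding them in terms of the quantity that is being estimated.

\subsection{Bounded and non-differentiable scores}\label{sec:curv}

A bounded score gives no curvature at large residuals, so $K$ can be singular. We change the loss wherever a fitted value is more than a constant $\delta$ away from the truth. The modified problem is strongly convex on an event that does not involve the signs of the errors. We then show that its solution never reaches the modified region, so that it equals $\bh$. These two steps are the only source of the factor $\log p$.

Huber's score has kinks, and for it we replace sign changes by infinitesimal changes of the errors. Conditioning on absolute values and localizing a loss are classical devices. Bounding the fluctuations of M-estimators by Poincar\'e inequalities follows \citet{Lei2018}.

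\section{Algorithm}\label{sec:alg}

The procedure that we analyze is the standard one. It needs no sample splitting and no bias correction.

\medskip\noindent{\bf Step 1.} Compute $\bh$ from \eqref{eq:M}, and the residuals $\widehat\ve_i=y_i-x_i^\top\bh$.

\medskip\noindent{\bf Step 2.} Compute $\widehat H=\sum_i\psi'(\widehat\ve_i)x_ix_i^\top$ and $\widehat v=\widehat H^{-1}a$, with a generalized inverse if necessary.

\medskip\noindent{\bf Step 3.} Report the interval $a^\top\bh\pm\Phi^{-1}(1-\alpha/2)\,\widehat\sigma_a$, where
\[
\widehat\sigma_a^2=\sum_i(x_i^\top\widehat v)^2\,\psi(\widehat\ve_i)^2 .
\]

\section{Main results}

Section~\ref{sec:ass} lists the conditions. Sections~\ref{sec:con} and~\ref{sec:norm} give consistency and normality, and Section~\ref{sec:nec} shows that the growth condition cannot be improved. Throughout, $\bh$ is any measurable minimizer in \eqref{eq:M}, and the design, the errors and the contrast may change with $n$.

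\subsection{Assumptions}\label{sec:ass}

\begin{assumption}\label{as:X}\textnormal{(Design)}
The matrix $X$ is deterministic and has rank $p$.
\end{assumption}

\begin{assumption}\label{as:err}\textnormal{(Errors)}
The errors are independent, and $\ve_i$ has the same law as $-\ve_i$.
\end{assumption}

\begin{assumption}\label{as:psi}\textnormal{(Score)}
The loss is even and convex, $\rho(0)=0$, and one of the following holds.
\begin{itemize}
\item[(a)] We have $|\psi|\le1$ and $0\le\psi'\le1$, and $\psi'$ is $1$-Lipschitz. For some $\delta,\kappa\in(0,1]$ and all $i$,
\[
\E\inf_{|s|\le2\delta}\psi'(\ve_i-s)\ge2\kappa .
\]
In this case put $c_1=\delta/16$ and $r_n=h/\kappa^4$.
\item[(b)] The score is Huber's, $\psi(e)=\max\{-1,\min(e,1)\}$, with the convention $\psi'(e)=\One{|e|<1}$. The errors have densities $f_i$ with $0<\fl\le f_i\le\bar f$ on $[-2,2]$. In this case put $\delta=1/4$, $\kappa=\fl/4$, $c_1=\fl^2/2$ and $r_n=h^{1/3}$.
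\end{itemize}
\end{assumption}

Multiplying $\rho$ by a constant does not change $\bh$, so (a) covers every bounded score with a Lipschitz derivative. If $\E\psi'(\ve_i)\ge\gamma>0$, one may take $\delta=\kappa=\gamma/4$. No density and no moment of the errors is required. In (b), any other tuning constant reduces to $1$ by rescaling the data.

The letter $C$ denotes constants that depend only on $\delta$ under (a), and only on $\fl,\bar f$ under (b).

\begin{assumption}\label{as:growth}\textnormal{(Growth conditions)}
The numbers $\delta$, $\fl$ and $\bar f$ do not depend on $n$, and $\min_i\E\psi(\ve_i)^2$ is bounded away from zero. Moreover,
\[
r_n\to0\qquad\text{and}\qquad h\log p\le c_1\delta^2\kappa^2/2 .
\]
\end{assumption}

For a fixed score and a fixed error law, the last display says that $h\to0$ and $h\log p\le c$ for a constant $c>0$. We keep track of $\kappa$ for the application in Section~\ref{sec:median}.

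\subsection{Consistency results}\label{sec:con}

\begin{theorem}\label{thm:con}
Suppose that Assumptions \ref{as:X}--\ref{as:psi} hold and $h\le c_1\kappa^2$. For $0<s\le\delta$,
\begin{equation}\label{eq:sup}
\P\Big\{\max_i|x_i^\top(\bh-\bs)|\ge s\Big\}\le\frac{3p}{h}\exp\Big(-\frac{c_1\kappa^2s^2}{h}\Big).
\end{equation}
Let $\pi_n$ be the right side of \eqref{eq:sup} at $s=\delta$. The minimizer in \eqref{eq:M} is unique with probability at least $1-\pi_n$, and for all $a\neq0$ and $\tau>0$,
\begin{equation}\label{eq:subg}
\P\big\{|a^\top(\bh-\bs)|\ge\tau\norm a_X/\kappa\big\}\le2e^{-c_1\tau^2}+\pi_n .
\end{equation}
\end{theorem}

Outside an event of probability $\pi_n$, every contrast thus has Gaussian tails on the least squares scale, however heavy the tails of the errors. For fixed $\kappa$, the fitted values are uniformly consistent when $h\log(2p)\to0$.

\subsection{Normality result}\label{sec:norm}

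\begin{theorem}\label{thm:norm}
Suppose that Assumptions \ref{as:X}--\ref{as:psi} hold and $h\le c_1\kappa^2$. For all $a\neq0$ and $\tau>0$, the remainder in \eqref{eq:R} satisfies
\begin{equation}\label{eq:rem}
\P\{|R_a|>\tau\norm u\}\le Cr_n/\tau^2+\pi_n .
\end{equation}
If Assumption~\ref{as:growth} also holds, then for every sequence of nonzero contrasts,
\[
\frac{a^\top(\bh-\bs)}{\sigma_a}\to_d\mathcal N(0,1)\qquad\text{and}\qquad\frac{\widehat\sigma_a}{\sigma_a}\to_p1 .
\]
\end{theorem}

The interval of Section~\ref{sec:alg} therefore has asymptotic coverage $1-\alpha$. For a fixed smooth score the remainder has relative order $\sqrt h$, and the dimension enters only through the exceptional probability $\pi_n$. For balanced designs the theorem allows $p$ to be a small multiple of $n/\log n$.

\subsection{Necessity of the growth condition}\label{sec:nec}

Let $m$ be even, let $\lambda\in[0,1]$, and let $a=p^{-1/2}(1,\dots,1)^\top$. Take a one-way layout in which each of the $p$ coordinate vectors is repeated $m$ times. Add one row $x_0=\lambda a$, whose error we call $\ve_0$. Then $X^\top X=mI_p+\lambda^2aa^\top$, so
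\[
\frac1{m+1}\le h\le\frac1m,\qquad\norm a_X^2=\frac1{m+\lambda^2}.
\]

\begin{theorem}\label{thm:nec}
Consider this design with i.i.d.\ errors, as $m\to\infty$ and $p=p_m$. In \textnormal{(i)} and \textnormal{(ii)}, let the errors be standard normal. Let $\psi$ be continuous, odd, strictly increasing on $[-k,k]$ and constant on $[k,\infty)$, for some $k>0$. Suppose that $\log p\ge C_0m$, where $C_0=2-2\log\{1-\Phi(k+1)\}$.
\begin{itemize}
\item[(i)] If $\lambda=1$, then with probability tending to one every minimizer satisfies $a^\top(\bh-\bs)=\ve_0$.
\item[(ii)] There are $\lambda_m\in(0,1]$ and $M_m\ge e^m$ such that the minimizer is unique with probability tending to one, and $a^\top(\bh-\bs)/M_m$ converges to the uniform law on $\{-1,1\}$.
\item[(iii)] If $\rho(e)=|e|$, the errors are standard normal and $p/m\to\infty$, then the conclusion of \textnormal{(ii)} holds for some $M_m$ with $M_m\sqrt m\to\infty$.
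\item[(iv)] Let $\psi$ be continuous, odd, bounded and strictly increasing on $\R$. If $\lambda=0$ and $(\log p)/m\to\infty$, there is a symmetric error law, not depending on $m$, for which $\liminf\P\{|a^\top(\bh-\bs)|>\sqrt p\}\ge1/2$.
\end{itemize}
\end{theorem}

Parts (i) and (ii) apply to Huber's score and to infinitely differentiable scores. With $p=\lceil e^{C_0m}\rceil$ we have $h\to0$, $h\log p\to C_0$ and $p\asymp n/\log n$. The conjecture is therefore false, and the condition of Theorem~\ref{thm:norm} is sharp up to the value of the constant.

In (i) all leverages are asymptotically equal, yet the estimator of the contrast interpolates one observation and ignores all the others. Its error is of order $1$ instead of $m^{-1/2}$. In (ii), by the convergence of types theorem, no centering and scaling gives a nondegenerate normal limit. Part (iii) shows that a discontinuous score can fail as soon as $hp\to\infty$. Part (iv) shows that strict convexity alone does not remove the logarithm.

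One-way layouts were also used as counterexamples by \citet{Lei2018}, with groups of bounded size. Here the groups grow. The failure in (i) and (ii) comes from the rare groups whose loss is flat, because the extra row pushes all of them in the same direction.

\section{Examples}

\subsection{Smoothed median regression}\label{sec:median}

Let $\bh_\omega$ minimize $\sum_i\omega\log\cosh\{(y_i-x_i^\top b)/\omega\}$. Up to a constant, this loss is the absolute value convolved with a logistic kernel. So $\bh_\omega$ is a smoothed median regression estimator in the sense of \citet{Fernandes2021}.

\begin{corollary}\label{cor:med}
Suppose that Assumption~\ref{as:X} holds. Let the errors be i.i.d.\ with a fixed, bounded, symmetric density $f$ that is continuous and positive at zero. If $h\log(2p)\to0$ and $\omega=\{h\log(2p)\}^{1/5}$, then for every sequence of nonzero contrasts,
\[
a^\top(\bh_\omega-\bs)/\norm a_X\to_d\mathcal N\big(0,\{2f(0)\}^{-2}\big).
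\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:norm} to the data $y_i/\omega$ with $\psi=\tanh$ and $\delta=1$. The expectation in Assumption~\ref{as:psi}(a) is at least $\cosh^{-2}(3)\,\P\{|\ve_i|\le\omega\}$. We may thus take $\kappa=c\,\omega$ with a constant $c>0$. Then $h/\kappa^4\to0$ and $(h\log p)/\kappa^2\to0$. By dominated convergence, $\E\psi(\ve_i/\omega)^2\to1$ and $\omega^{-1}\E\psi'(\ve_i/\omega)\to2f(0)$.
\end{proof}

This is the classical limit of least absolute deviations. By Theorem~\ref{thm:nec}(iii), the unsmoothed estimator can fail to have it under the same conditions. For symmetric errors and balanced designs, the corollary replaces the condition $p^{8/3}/n\to0$ of \citet{He2023} by $p\log(2p)/n\to0$.

\subsection{Scores that level off slowly}

The logarithm can be removed when the loss keeps some curvature at large residuals and the errors have light tails.

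\begin{theorem}\label{thm:nolog}
Suppose that Assumption~\ref{as:X} holds. Let $\psi$ be odd with $|\psi|\le1$. Suppose that $\psi'$ is $1$-Lipschitz and that $c_2/(1+e^2)\le\psi'(e)\le1$ for some $c_2>0$ and all $e$. Let $\ve_i=q_i(g_i)$, where the $g_i$ are independent standard normal and the $q_i$ are odd and $\ell$-Lipschitz. There are $c,C>0$, depending only on $c_2$ and $\ell$, such that $h\le c$ implies
\[
\E R_a^2\le Ch\norm u^2 .
\]
In particular, $a^\top(\bh-\bs)/\sigma_a\to_d\mathcal N(0,1)$ if $c_2$ and $\ell$ are fixed, $\min_i\E\psi(\ve_i)^2$ is bounded away from zero, and $h\to0$.
\end{theorem}

With Gaussian errors, the conjecture is thus true for $\psi=(2/\pi)\arctan$ and false for Huber's own score.

\section{Discussion}

For symmetric errors, the classical normal approximation for robust regression holds for all designs up to $h\asymp1/\log p$, and in general no further. The proof keeps the decorrelated score and changes the vector to which it is applied: the effect of one observation replaces the whole estimation error.

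Several questions remain. The constants in Theorems~\ref{thm:norm} and~\ref{thm:nec} do not match. Theorems~\ref{thm:nec} and~\ref{thm:nolog} do not characterize all pairs of a score and an error law for which $h\to0$ suffices. We have also treated the scale in the loss as fixed, whereas in practice it is estimated.

\begin{thebibliography}{99}

\bibitem[Arellano et~al.(2026)]{Arellano2026}
M.~Arellano, A.~Higgins, and M.~Weidner. Quantile methods in large panels with fixed effects. arXiv:2610.38665, 2026.

\bibitem[Bellec et~al.(2022)]{Bellec2022}
P.~C. Bellec, Y.~Shen, and C.-H. Zhang. Asymptotic normality of robust M-estimators with convex penalty. \emph{Electron. J. Stat.}, 16:5591--5622, 2022.

\bibitem[Boucheron et~al.(2013)]{BLM}
S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[Chiang and Wu(2026)]{ChiangWu2026}
H.~D. Chiang and W.~B. Wu. Bias correction and inference for panel quantile regression. arXiv:2610.36443, 2026.

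\bibitem[Dai and Kolar(2020)]{DaiKolar2020}
R.~Dai and M.~Kolar. Post-selection inference on high-dimensional varying-coefficient quantile regression model. arXiv:2002.07370, 2020.

\bibitem[Donoho and Montanari(2016)]{DonohoMontanari2016}
D.~Donoho and A.~Montanari. High dimensional robust M-estimation: asymptotic variance via approximate message passing. \emph{Probab. Theory Related Fields}, 166:935--969, 2016.

\bibitem[El~Karoui et~al.(2013)]{ElKaroui2013}
N.~El~Karoui, D.~Bean, P.~J. Bickel, C.~Lim, and B.~Yu. On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci. USA}, 110:14557--14562, 2013.

\bibitem[Fernandes et~al.(2021)]{Fernandes2021}
M.~Fernandes, E.~Guerre, and E.~Horta. Smoothing quantile regressions. \emph{J. Bus. Econom. Statist.}, 39:338--357, 2021.

\bibitem[He and Shao(2000)]{HeShao2000}
X.~He and Q.-M. Shao. On parameters of increasing dimensions. \emph{J. Multivariate Anal.}, 73:120--135, 2000.

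\bibitem[He et~al.(2023)]{He2023}
X.~He, X.~Pan, K.~M. Tan, and W.-X. Zhou. Smoothed quantile regression with large-scale inference. \emph{J. Econometrics}, 232:367--388, 2023.

\bibitem[Huber(1973)]{Huber1973}
P.~J. Huber. Robust regression: asymptotics, conjectures and Monte Carlo. \emph{Ann. Statist.}, 1:799--821, 1973.

\bibitem[Huber(1981)]{Huber1981}
P.~J. Huber. \emph{Robust Statistics}. Wiley, 1981.

\bibitem[Ledoux and Talagrand(1991)]{LT}
M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem[Lei et~al.(2018)]{Lei2018}
L.~Lei, P.~J. Bickel, and N.~El~Karoui. Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields}, 172:983--1079, 2018.

\bibitem[Lin et~al.(2024)]{Lin2024}
L.~Lin, F.~Su, W.~Mou, P.~Ding, and M.~J. Wainwright. When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909, 2024.

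\bibitem[Mammen(1989)]{Mammen1989}
E.~Mammen. Asymptotics with increasing dimension for robust regression with applications to the bootstrap. \emph{Ann. Statist.}, 17:382--400, 1989.

\bibitem[Neyman(1959)]{Neyman1959}
J.~Neyman. Optimal asymptotic tests of composite statistical hypotheses. In \emph{Probability and Statistics: The Harald Cram\'er Volume}, pages 213--234, 1959.

\bibitem[Ning and Liu(2017)]{NingLiu2017}
Y.~Ning and H.~Liu. A general theory of hypothesis tests and confidence regions for sparse high dimensional models. \emph{Ann. Statist.}, 45:158--195, 2017.

\bibitem[Portnoy(1985)]{Portnoy1985}
S.~Portnoy. Asymptotic behavior of M estimators of $p$ regression parameters when $p^2/n$ is large. II. Normal approximation. \emph{Ann. Statist.}, 13:1403--1417, 1985.

\bibitem[Tropp(2012)]{Tropp2012}
J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434, 2012.

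\bibitem[Welsh(1989)]{Welsh1989}
A.~H. Welsh. On M-processes and M-estimation. \emph{Ann. Statist.}, 17:337--361, 1989.

\bibitem[Yohai and Maronna(1979)]{YohaiMaronna1979}
V.~J. Yohai and R.~A. Maronna. Asymptotic behavior of M-estimators for the linear model. \emph{Ann. Statist.}, 7:258--268, 1979.

\end{thebibliography}

\appendix
\section{Technical details}\label{app}

\subsection{Notations}\label{sec:not}

By equivariance we assume that $\bs=0$. Except in Section~\ref{sec:pfnec}, we also assume that $X^\top X=I_p$. Then
\[
h_i=\norm{x_i}^2,\qquad\norm a_X=\norm a,\qquad\norm u=\norm v,\qquad\max_i|u_i|\le\sqrt h\,\norm u,
\]
and $\norm{X^\top y}\le\norm y$ for all $y\in\R^n$. Write $\eta=h/\kappa^2$ and $\E[Z;A]=\E[Z\mathbf 1_A]$. The vector
\begin{equation}\label{eq:zeta}
\zeta=\sum_i\{\gamma_i-\psi'(\ve_i)\}u_ix_i\qquad\text{satisfies}\qquad\E\norm\zeta^2\le\sum_iu_i^2h_i\le h\norm u^2,
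\end{equation}
because its summands are independent and centered. The published inequalities that we use are stated in Section~\ref{sec:tools}.

\paragraph{The modified score.}
Define $\chi$ by $\chi(0)=0$ and $\chi'(t)=\min\{1,(2-|t|/\delta)_+\}$. It is odd, $\chi(t)=t$ for $|t|\le\delta$, and $|\chi(t)|\le\min\{|t|,3\delta/2\}$. Put
\[
\phi(e,t)=t-\chi(t)-\psi(e-\chi(t)),\qquad
w(e,t)=\chi'(t)\,\psi'(e-\chi(t))+1-\chi'(t).
\]
The function $\phi(e,\cdot)$ is absolutely continuous with derivative $w(e,\cdot)$. Also $w(e,0)=\psi'(e)$ and
\begin{equation}\label{eq:phi}
\phi(-e,-t)=-\phi(e,t),\qquad\phi(e,t)=-\psi(e-t)\quad\text{for }|t|\le\delta .
\end{equation}
Under Assumption~\ref{as:psi}(a), $w(e,\cdot)$ is Lipschitz with constant $L=2/\delta$.

\paragraph{Conditioning.}
In case (a), let $\cF$ be generated by $|\ve_1|,\dots,|\ve_n|$. Given $\cF$, the errors are these magnitudes times independent uniform signs. Put $\xi_i=\inf_{|s|\le2\delta}\psi'(\ve_i-s)$. This is $\cF$-measurable because $\psi'$ is even.

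In case (b), let the $\xi_i$ be independent Bernoulli variables with mean $2\kappa=\fl/2$, and let them generate $\cF$. If $\xi_i=1$, draw $\ve_i$ uniformly from $[-1/2,1/2]$. If $\xi_i=0$, draw it from the density $(f_i-2\kappa\mathbf 1_{[-1/2,1/2]})/(1-2\kappa)$, which is symmetric and at least $\fl/2$ on $[-2,2]$. Then $\ve_i$ has density $f_i$. We make these draws by the quantile transform of independent standard normal variables $g_i$, independent of $\cF$. Let $e_i$ be $\ve_i$ clipped to $[-2,2]$. Given $\cF$, it is an odd function of $g_i$ with Lipschitz constant at most $1/\fl$. The values of $\phi(\ve_i,\cdot)$, $\psi(\ve_i)$ and $\psi'(\ve_i)$ do not change if $\ve_i$ is replaced by $e_i$.

In both cases the $\xi_i\in[0,1]$ are independent, $\E\xi_i\ge2\kappa$, and
\begin{equation}\label{eq:w}
\xi_i\le w(\ve_i,t)\le1\qquad\text{for all }t .
\end{equation}
In particular $H\succeq2\kappa I_p$. Define the $\cF$-measurable event
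\[
G=\Big\{\sum_i\xi_ix_ix_i^\top\succeq\kappa I_p\Big\}.
\]

\paragraph{The modified estimator.}
On $G$, by \eqref{eq:w}, the map $b\mapsto\sum_ix_i\phi(\ve_i,x_i^\top b)$ is the gradient of a $\kappa$-strongly convex function. Let $\bt$ be its unique zero, and put
\begin{gather*}
t_i=x_i^\top\bt,\qquad w_i=w(\ve_i,t_i),\qquad K=\sum_iw_ix_ix_i^\top\succeq\kappa I_p,\\
z=XK^{-1}a,\qquad\widetilde R=a^\top\bt-\sum_iu_i\psi(\ve_i).
\end{gather*}
By \eqref{eq:phi}, $\bt$ and $\widetilde R$ are odd functions of the errors. Hence on $G$ both have conditional mean zero given $\cF$.

Let $\cE=G\cap\{\max_i|t_i|<\delta\}$. On $\cE$, the objective in \eqref{eq:M} has the same gradient as the modified one in a neighborhood of $\bt$. It is convex everywhere and strongly convex in that neighborhood, so $\bt$ is its unique minimizer. Thus
\begin{equation}\label{eq:onE}
\bh=\bt,\qquad R_a=\widetilde R,\qquad\widehat H=K,\qquad X\widehat v=z\qquad\text{on }\cE .
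\end{equation}

\subsection{Proof of Theorem \ref{thm:norm}}

Section~\ref{sec:pfcon} shows that $\P(\cE^c)\le\pi_n$. Inequality \eqref{eq:rem} then follows from \eqref{eq:onE}, Lemma~\ref{lem:R} below and Chebyshev's inequality.

Now let Assumption~\ref{as:growth} hold. Then $\eta\to0$ and
\[
\pi_n\le3h^{-1}\exp\{-c_1\delta^2\kappa^2/(2h)\}.
\]
This tends to zero, because $\kappa^2/h\ge h^{-1/2}$ for large $n$ in both cases. We also have $\sigma_a\asymp\norm u$, so $R_a=o_p(\sigma_a)$. The variables $u_i\psi(\ve_i)$ are independent, centered and bounded by $\sqrt h\norm u$. Lindeberg's theorem and \eqref{eq:R} give the normal limit.

For the standard error, let $\bar\sigma^2=\sum_iu_i^2\psi(\ve_i)^2$. Its mean is $\sigma_a^2$ and its variance is at most $\sum_iu_i^4\le h\norm u^4$. So $\bar\sigma/\sigma_a\to_p1$. On $\cE$ we have $\widehat\sigma_a^2=\sum_iz_i^2\psi(\ve_i-t_i)^2$, and the triangle inequality gives
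\[
|\widehat\sigma_a-\bar\sigma|\le\norm{z-u}+\Big(\sum_iu_i^2t_i^2\Big)^{1/2}.
\]
Both terms are $o_p(\norm u)$, by Lemmas~\ref{lem:z} and~\ref{lem:conc}. \qed

\subsection{Lemmas for the normality result}

In this section and the next, Assumptions \ref{as:X}--\ref{as:psi} hold and $\eta\le c_1$. The proofs here use Lemmas~\ref{lem:flip}--\ref{lem:conc}, which are proved independently in Section~\ref{sec:pfcon}.

Decorrelation enters through the following bound. For any weights $\tilde w_i$ and $\widetilde K=\sum_i\tilde w_ix_ix_i^\top$,
\begin{equation}\label{eq:decor}
\norm{(H-\widetilde K)v}=\Big\lVert\sum_i(\gamma_i-\tilde w_i)u_ix_i\Big\rVert
\le\norm\zeta+\Big(\sum_iu_i^2\{\tilde w_i-\psi'(\ve_i)\}^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:z}
We have $\E[\norm{z-u}^2;G]\le Cr_n\norm u^2$.
\end{lemma}

\begin{proof}
Since $z-u=XK^{-1}(H-K)v$, we have $\norm{z-u}\le\kappa^{-1}\norm{(H-K)v}$. We apply \eqref{eq:decor} with $\tilde w_i=w_i$.

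In case (a), $|w_i-\psi'(\ve_i)|\le L|t_i|$. By \eqref{eq:zeta} and Lemma~\ref{lem:conc}, the expectation is at most $C\kappa^{-2}(h+\eta)\norm u^2\le Cr_n\norm u^2$.

In case (b), define
\[
N=\big\{i:|t_i|\ge\min(\delta,\,\big||e_i|-1\big|)\big\},\qquad\nu^2=\sum_{i\in N}u_i^2 .
\]
If $i\notin N$, then $|t_i|<\delta$, and $e_i$ and $e_i-t_i$ lie in the interior of the same linear piece of $\psi$. So $w_i=\psi'(\ve_i)$, and the last term in \eqref{eq:decor} is at most $\nu$. For $s=h^{1/3}\le\delta$, Lemma~\ref{lem:conc} gives
\[
\P(\{i\in N\}\cap G)\le\P\big\{\big||\ve_i|-1\big|\le s\big\}+\P(\{|t_i|\ge s\}\cap G)\le4\bar fs+Ch/s^2 .
\]
Therefore
\begin{equation}\label{eq:nu}
\E[\nu^2;G]\le Ch^{1/3}\norm u^2 .
\end{equation}
Together with \eqref{eq:zeta}, this proves the claim.
\end{proof}

\begin{lemma}\label{lem:R}
We have $\E[\widetilde R^2;G]\le Cr_n\norm u^2$.
\end{lemma}

\begin{proof}
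\emph{Case (a).} Condition on $\cF$ and work on $G$. A superscript $(j)$ means that the sign of $\ve_j$ has been changed. In the notation of Lemma~\ref{lem:flip},
\[
\widetilde R^{(j)}-\widetilde R=a^\top d^j+2u_j\psi(\ve_j)=(z_j-u_j)\Delta_j+u_j\{\Delta_j+2\psi(\ve_j)\}-Q_j .
\]
Here $|\Delta_j|\le2$ and $|\Delta_j+2\psi(\ve_j)|\le2|t_j^{(j)}|$. Moreover $\sum_jQ_j^2\le C\eta^2(\norm u^2+\norm{z-u}^2)$. Since $\eta\le1$,
\[
\sum_j(\widetilde R^{(j)}-\widetilde R)^2\le C\Big\{\norm{z-u}^2+\sum_ju_j^2\big(t_j^{(j)}\big)^2+\eta\norm u^2\Big\}.
\]
The variables $t_j^{(j)}$ and $t_j$ have the same conditional law, and $\widetilde R$ has conditional mean zero. We apply the variance bound of Lemma~\ref{lem:cube}, integrate over $G$, and use Lemmas~\ref{lem:z} and~\ref{lem:conc}. As $\eta\le r_n$, the claim follows.

\emph{Case (b).} Condition on $\cF$, work on $G$, and regard $\widetilde R$ as a function of the clipped errors $e$. It is Lipschitz by Lemma~\ref{lem:lip}. Let $e'$ be a second vector, with the slopes $\tilde w_i,\bar w_i$ of that lemma, and write $\psi(e_i')-\psi(e_i)=\check w_i(e_i'-e_i)$ with $\check w_i\in[0,1]$. Since $a=Hv$, identity \eqref{eq:lip} gives
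\[
\widetilde R(e')-\widetilde R(e)=v^\top(H-\widetilde K)\{\bt(e')-\bt(e)\}+\sum_iu_i(\bar w_i-\check w_i)(e_i'-e_i).
\]
Let $N$ and $\nu$ be as in the proof of Lemma~\ref{lem:z}, evaluated at $e$. If $e'$ is close enough to $e$, we may take $\tilde w_i=\bar w_i=\check w_i=\psi'(e_i)$ for every $i\notin N$. By \eqref{eq:decor} and Lemma~\ref{lem:lip},
\[
\limsup_{e'\to e}\frac{|\widetilde R(e')-\widetilde R(e)|}{\norm{e'-e}}\le\frac{\norm\zeta+\nu}{\kappa}+\nu .
\]
As a function of the normal variables $g_i$, $\widetilde R$ is thus Lipschitz and centered, and its gradient has norm at most $C(\norm\zeta+\nu)$ almost everywhere. Now apply the variance bound of Lemma~\ref{lem:gauss}, integrate over $G$, and use \eqref{eq:zeta} and \eqref{eq:nu}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:con}}\label{sec:pfcon}

Let $0<s\le\delta$ and $\Lambda=c_1\kappa^2s^2$. We claim that
\begin{equation}\label{eq:bad}
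\P(G^c)+\P\Big(\Big\{\max_i|t_i|\ge s\Big\}\cap G\Big)\le\frac{3p}{h}e^{-\Lambda/h}.
\end{equation}
If $h>\Lambda$, the right side exceeds one and there is nothing to prove. Suppose that $h\le\Lambda$. Lemma~\ref{lem:chernoff}, applied to the matrices $\xi_ix_ix_i^\top$, gives
\[
\P(G^c)\le pe^{-\kappa/(4h)}\le(p/h)e^{-\Lambda/h}.
\]
By Lemma~\ref{lem:conc} below, the second term in \eqref{eq:bad} is at most $2\sum_{i:h_i>0}e^{-\Lambda/h_i}$. The function $x\mapsto x^{-1}e^{-\Lambda/x}$ increases on $(0,\Lambda]$, so
\[
\sum_{i:h_i>0}e^{-\Lambda/h_i}\le\sum_i\frac{h_i}{h}e^{-\Lambda/h}=\frac ph e^{-\Lambda/h}.
\]
This proves \eqref{eq:bad}, and with $s=\delta$ it gives $\P(\cE^c)\le\pi_n$. Uniqueness and \eqref{eq:sup} now follow from \eqref{eq:onE}. Inequality \eqref{eq:subg} follows from \eqref{eq:onE} and Lemma~\ref{lem:conc}. \qed

\medskip
It remains to prove three lemmas. The first is the main step for smooth scores.

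\begin{lemma}\label{lem:flip}
Consider case \textnormal{(a)}. Fix magnitudes for which $G$ holds, and fix any signs. Let $\bt^{(j)}$ be the modified estimator after the sign of $\ve_j$ is changed, and put
\[
d^j=\bt^{(j)}-\bt,\qquad t_j^{(j)}=x_j^\top\bt^{(j)},\qquad
\Delta_j=\psi\big(-\ve_j-\chi(t_j^{(j)})\big)-\psi\big(\ve_j-\chi(t_j^{(j)})\big).
\]
For every $a\in\R^p$, with $z=XK^{-1}a$, we have $a^\top d^j=z_j\Delta_j-Q_j$, where
\[
\sum_jQ_j^2\le64L^2\eta^2\norm z^2\qquad\text{and}\qquad\sum_j(a^\top d^j)^2\le16\norm a^2/\kappa^2 .
\]
\end{lemma}

\begin{proof}
Put $D_{ij}=x_i^\top d^j$. Subtracting the equations that define $\bt^{(j)}$ and $\bt$ gives
\begin{equation}\label{eq:diff}
\sum_ix_i\{\phi(\ve_i,t_i+D_{ij})-\phi(\ve_i,t_i)\}=x_j\Delta_j,\qquad|\Delta_j|\le2 .
\end{equation}
Take the inner product with $d^j$. By \eqref{eq:w} and the definition of $G$, we get $\kappa\norm{d^j}^2\le2\sqrt h\norm{d^j}$. Hence the column sums of $(D_{ij}^2)$ satisfy
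\begin{equation}\label{eq:col}
\sum_iD_{ij}^2=\norm{d^j}^2\le4\eta .
\end{equation}
We next show that the largest row sum, $\Gamma=\max_i\sum_jD_{ij}^2$, is of the same order.

The expression in braces in \eqref{eq:diff} equals $w_iD_{ij}+E_{ij}$ with $|E_{ij}|\le LD_{ij}^2$. So $Kd^j=x_j\Delta_j-\sum_ix_iE_{ij}$, where the matrix $K$ does not depend on $j$. Multiplying by $a^\top K^{-1}$ gives $a^\top d^j=z_j\Delta_j-Q_j$ with $Q_j=\sum_iz_iE_{ij}$. By the Cauchy--Schwarz inequality and \eqref{eq:col},
\begin{equation}\label{eq:Q}
\sum_jQ_j^2\le L^2\sum_j\Big(\sum_iD_{ij}^2\Big)\Big(\sum_iz_i^2D_{ij}^2\Big)\le4L^2\eta\,\Gamma\norm z^2 .
\end{equation}
Consequently, for every $a$,
\begin{equation}\label{eq:self}
\sum_j(a^\top d^j)^2\le8\norm z^2(1+L^2\eta\,\Gamma),\qquad\norm z\le\norm a/\kappa .
\end{equation}
Choose $a=x_i$. The left side of \eqref{eq:self} is then the $i$th row sum, and $\norm z^2\le\eta$. Taking the maximum over $i$ yields
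\[
\Gamma\le8\eta+8L^2\eta^2\,\Gamma .
\]
Since $\eta\le c_1\le1/(4L)$, we have $8L^2\eta^2\le1/2$. As $\Gamma$ is finite, $\Gamma\le16\eta$, and so $L^2\eta\,\Gamma\le1$. Substituting in \eqref{eq:Q} and \eqref{eq:self} gives both bounds.
\end{proof}

\begin{lemma}\label{lem:lip}
Consider case \textnormal{(b)}, and fix $\xi_1,\dots,\xi_n$ for which $G$ holds. Let $e,e'\in[-2,2]^n$ satisfy $|e_i|,|e_i'|\le1/2$ whenever $\xi_i=1$. There are slopes $\tilde w_i\in[\xi_i,1]$ and $\bar w_i\in[0,1]$ such that, with $\widetilde K=\sum_i\tilde w_ix_ix_i^\top$,
\begin{equation}\label{eq:lip}
\widetilde K\{\bt(e')-\bt(e)\}=\sum_ix_i\bar w_i(e_i'-e_i).
\end{equation}
In particular, $\norm{\bt(e')-\bt(e)}\le\norm{e'-e}/\kappa$.
\end{lemma}

\begin{proof}
Let $t_i$ and $t_i'$ be the two sets of fitted values. By \eqref{eq:w}, and because $\psi$ is nondecreasing and $1$-Lipschitz, we can write
\[
\phi(e_i',t_i')-\phi(e_i',t_i)=\tilde w_i(t_i'-t_i),\qquad\phi(e_i',t_i)-\phi(e_i,t_i)=-\bar w_i(e_i'-e_i),
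\]
with slopes in the stated ranges. Add these two identities, multiply by $x_i$ and sum over $i$. The left side vanishes, which gives \eqref{eq:lip}. The last claim follows from $\widetilde K\succeq\kappa I_p$.
\end{proof}

\begin{lemma}\label{lem:conc}
On $G$, for all $a\neq0$ and $\tau>0$,
\[
\P\big\{|a^\top\bt|\ge\tau\norm a/\kappa\bigm|\cF\big\}\le2e^{-c_1\tau^2}.
\]
In particular, $\E[t_i^2\mid\cF]\le C\eta$ on $G$.
\end{lemma}

\begin{proof}
The variable $a^\top\bt$ has conditional mean zero. In case (a), Lemmas~\ref{lem:flip} and~\ref{lem:cube} give the bound $2e^{-\tau^2/16}$. In case (b), Lemma~\ref{lem:lip} shows that $a^\top\bt$ is a Lipschitz function of the $g_i$ with constant $\norm a/(\kappa\fl)$. Lemma~\ref{lem:gauss} then gives the bound $2e^{-\fl^2\tau^2/2}$. For the last claim, take $a=x_i$ and integrate the tail.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}\label{sec:pfnec}

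Let $\ve_{j1},\dots,\ve_{jm}$ be the errors of group $j$, and let $\rho(0)=0$. The objective is
\begin{equation}\label{eq:obj}
\sum_{j=1}^p\sum_{l=1}^m\rho(\ve_{jl}-b_j)+\rho(\ve_0-\lambda a^\top b).
\end{equation}
The minimizers of $\theta\mapsto\sum_l\rho(\ve_{jl}-\theta)$ form an interval $[\beta_j^-,\beta_j^+]\subset[\min_l\ve_{jl},\max_l\ve_{jl}]$. By symmetry, $\beta_j^-$ has the same law as $-\beta_j^+$. For normal errors, put
\[
A^\pm=p^{-1/2}\sum_j\beta_j^\pm,\qquad M_m=\E A^+=\frac{\sqrt p}2\,\E(\beta_1^+-\beta_1^-).
\]
Then $\E A^-=-M_m$ and $\Var(A^\pm)=\Var(\beta_1^+)$.

In the setting of (i) and (ii), suppose that the first $m/2$ errors of a group exceed $k+1$ and the others are below $-k-1$. Then the score of that group vanishes on $[-1,1]$, so its interval has length at least $2$. Hence
\[
M_m\ge\sqrt p\,\{1-\Phi(k+1)\}^m\ge e^m .
\]
Also $\Var(\beta_1^+)\le\E\max_l\ve_{1l}^2\le m$. By Chebyshev's inequality,
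\begin{equation}\label{eq:A}
A^\pm/M_m\to_p\pm1 .
\end{equation}

\emph{Part (i).} By \eqref{eq:A}, $A^-\le\ve_0\le A^+$ with probability tending to one. On this event some $b\in\prod_j[\beta_j^-,\beta_j^+]$ has $a^\top b=\ve_0$. This $b$ minimizes the loss of each group and the last term of \eqref{eq:obj} simultaneously. Every minimizer of \eqref{eq:obj} must therefore do the same. Since $\rho$ vanishes only at zero, $a^\top\bh=\ve_0$.

\emph{Part (ii).} Fix $m$ and the errors, with $\ve_0>0$, and let $\lambda\downarrow0$. The value of \eqref{eq:obj} at $b=0$ does not depend on $\lambda$, so the minimizers stay bounded. With $S_j(\theta)=\sum_l\psi(\ve_{jl}-\theta)$, they satisfy
\[
S_j(\bh_j)=-\lambda p^{-1/2}\,\psi(\ve_0-\lambda a^\top\bh).
\]
For small $\lambda$ the right side lies in $(-\psi(k),0)$, and it tends to zero. The function $S_j$ is continuous and nonincreasing, with zero set $[\beta_j^-,\beta_j^+]$. So $\bh_j\to\beta_j^+$ and $a^\top\bh\to A^+$.

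For such $\lambda$ the minimizer is unique. Indeed, suppose that two minimizers differ in coordinate $j$. Every convex summand of \eqref{eq:obj} is affine on the segment between them. Each $\psi(\ve_{jl}-\cdot)$ is then constant on a nondegenerate interval, so it equals $\pm\psi(k)$ there. This makes $S_j(\bh_j)$ an integer multiple of $\psi(k)$, which it is not.

If $\ve_0<0$, the same argument applies with $A^-$. We can thus choose a deterministic $\lambda_m>0$ such that, with probability at least $1-1/m$, the minimizer is unique and $|a^\top\bh-A^{\operatorname{sign}(\ve_0)}|\le1$. The claim follows from \eqref{eq:A}.

\emph{Part (iii).} Now $\beta_j^\pm$ are the two middle order statistics. The spacing $\Phi(\beta_1^+)-\Phi(\beta_1^-)$ has mean $1/(m+1)$ and $\Phi'\le1/2$, so $M_m\ge\sqrt p/(m+1)$. Hence $M_m\sqrt m\to\infty$.

The variable $B=\Phi(\beta_1^+)$ has the Beta$(m/2+1,m/2)$ law, so $\E\{4B(1-B)\}^{-1}=(m-1)/(m-2)$. There is an absolute constant $C$ with $\Phi^{-1}(x)^2\le C[\{4x(1-x)\}^{-1}-1]$ on $(0,1)$. Therefore $\Var(\beta_1^+)\le C/(m-2)$, and \eqref{eq:A} holds again.

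Choose $\lambda_m\in(0,1]$ so that $\lambda_m\max(|A^+|,|A^-|)<|\ve_0|$ with probability at least $1-1/m$. On this event, if $\ve_0>0$, the subdifferential of \eqref{eq:obj} at $b=(\beta_j^+)_j$ is almost surely
\[
\big[-\lambda_mp^{-1/2},\,2-\lambda_mp^{-1/2}\big]^p .
\]
It contains zero in its interior. So this $b$ is the unique minimizer and $a^\top\bh=A^+$. If $\ve_0<0$, then $a^\top\bh=A^-$ in the same way.

\emph{Part (iv).} We have $p_m\to\infty$ and $p_m^{-1/(2m)}\to0$. So there is a symmetric law with $\P\{\ve>p_m\}\ge p_m^{-1/(2m)}$ for all large $m$. The coordinates $\bh_j$ are unique, independent and symmetric, and $\bh_j\ge\min_l\ve_{jl}$. Hence $\P\{\bh_j>p\}\ge p^{-1/2}$ and $\P\{\max_j|\bh_j|>p\}\to1$. Lemma~\ref{lem:levy} gives $\liminf\P\{|\sum_j\bh_j|>p\}\ge1/2$. \qed

\subsection{Proof of Theorem \ref{thm:nolog}}

No modification of the loss is needed here. Put $t_i=x_i^\top\bh$ and $w_i=\psi'(\ve_i-t_i)>0$, and let
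\[
W=\operatorname{diag}(w_i),\quad W_0=\operatorname{diag}(\psi'(\ve_i)),\quad K=X^\top WX,\quad z=XK^{-1}a,\quad P=XX^\top .
\]
The minimizer is unique and odd in $\ve$. By the implicit function theorem it is continuously differentiable, with $\nabla_\ve(a^\top\bh)=Wz$. We have $W\preceq I_n$, and $W^{1/2}XK^{-1}X^\top W^{1/2}$ is a projection. Thus, for every $y\in\R^n$,
\begin{equation}\label{eq:flow}
\norm{WXK^{-1}X^\top y}^2\le y^\top XK^{-1}X^\top y\le\sum_jy_j^2/w_j .
\end{equation}

Write $\norm{\cdot}_{L^q}$ for the $L^q(\P)$ norm, and let $M=\max_i\norm{t_i}_{L^4}$. This is finite, because $\sum_i\rho(\ve_i-t_i)\le\sum_i\rho(\ve_i)$ and $\rho$ grows linearly. By the lower bound on $\psi'$,
\[
\norm{1/w_j}_{L^2}\le C\norm{1+\ve_j^2+t_j^2}_{L^2}\le C(1+M^2).
\]
Taking $y=Xx_i$ in \eqref{eq:flow} gives $\norm{\nabla_\ve t_i}^2\le\sum_jP_{ij}^2/w_j$, and $\sum_jP_{ij}^2=h_i$. As $t_i$ is centered, the $L^4$ bound of Lemma~\ref{lem:gauss} and Minkowski's inequality yield $M^2\le Ch(1+M^2)$. For $h\le c$ we conclude that
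\begin{equation}\label{eq:M4}
M^2\le Ch,\qquad\max_j\norm{1/w_j}_{L^2}\le C .
\end{equation}

Next, $\nabla_\ve R_a=W(z-u)+(W-W_0)u$, and
\[
z-u=XK^{-1}(H-K)v=XK^{-1}X^\top\{X\zeta+(W_0-W)u\}.
\]
Using \eqref{eq:flow}, $w_j\le1$ and $|w_j-\psi'(\ve_j)|\le|t_j|$, we get
\[
\norm{\nabla_\ve R_a}^2\le C\sum_j\frac{(x_j^\top\zeta)^2+u_j^2t_j^2}{w_j}.
\]
The variable $x_j^\top\zeta$ is a sum of independent centered terms bounded by $|P_{ij}u_i|$. So $\norm{x_j^\top\zeta}_{L^4}^2\le\sqrt3\sum_iP_{ij}^2u_i^2$. By the Cauchy--Schwarz inequality and \eqref{eq:M4},
\[
\E\norm{\nabla_\ve R_a}^2\le C\sum_iu_i^2h_i+Ch\norm u^2\le Ch\norm u^2 .
\]
Since $R_a$ is centered, Lemma~\ref{lem:gauss} gives the bound on $\E R_a^2$. The normal limit follows from Lindeberg's theorem, as in the proof of Theorem~\ref{thm:norm}. \qed

\subsection{Concentration results}\label{sec:tools}

\begin{lemma}[Theorems 3.1 and 5.3 of \citealp{BLM}]\label{lem:cube}
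Let $T$ be a function of $n$ independent uniform signs. Let $T^{(j)}$ be its value after the $j$th sign is changed, and let $V=\sum_j(T^{(j)}-T)^2$. Then $\Var(T)\le\E V/4$. If $V\le V_0$ for all signs, then $\P\{|T-\E T|\ge\tau\}\le2e^{-\tau^2/V_0}$ for $\tau>0$.
\end{lemma}

\begin{lemma}\label{lem:gauss}
Let $T$ be a centered, locally Lipschitz function of a standard normal vector. Then $\E T^2\le\E\norm{\nabla T}^2$. If $\E T^4<\infty$, then $(\E T^4)^{1/2}\le5(\E\norm{\nabla T}^4)^{1/2}$. If $T$ is $\ell$-Lipschitz, then $\P\{|T|\ge\tau\}\le2e^{-\tau^2/(2\ell^2)}$ for $\tau>0$.
\end{lemma}

\begin{proof}
The first and last claims are the Gaussian Poincar\'e and concentration inequalities \citep[Theorems 3.20 and 5.6]{BLM}. For the second, let $x=(\E T^4)^{1/2}$ and $y=(\E\norm{\nabla T}^4)^{1/2}$. The Poincar\'e inequality, applied to $T$ and $T^2$, gives $x^2\le y^2+4xy$. Hence $x\le5y$.
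\end{proof}

\begin{lemma}[Theorem 1.1 of \citealp{Tropp2012}]\label{lem:chernoff}
Let $A_i$ be independent random $p\times p$ matrices with $0\preceq A_i\preceq hI_p$, and let $\mu=\lambda_{\min}(\sum_i\E A_i)$. Then $\P\{\lambda_{\min}(\sum_iA_i)\le\mu/2\}\le pe^{-\mu/(8h)}$.
\end{lemma}

\begin{lemma}[Proposition 2.3 of \citealp{LT}]\label{lem:levy}
If $Z_1,\dots,Z_p$ are independent and symmetric, then $\P\{\max_j|Z_j|>\tau\}\le2\,\P\{|\sum_jZ_j|>\tau\}$ for $\tau>0$.
\end{lemma}

\end{document}
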